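\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cG}{\mathcal G}
\newcommand{\dist}{\operatorname{dist}}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\title{The lattice homotopy conjecture for invertible states of quantum magnets in up to three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider quantum spin systems in dimension $d\le 3$ with an arbitrary space group symmetry and the on-site $\ZZ_2\times\ZZ_2$ symmetry of $\pi$-rotations. We prove that a symmetric invertible state, and in particular a symmetric short-range entangled state, can exist only if the lattice homotopy class of the half-odd-integer spins is trivial. This proves the conjecture of Po, Watanabe, Jian and Zaletel for these systems, for all $230$ space groups. We also prove the corresponding statement in every dimension, and for every finite on-site group, when the space group is torsion-free.
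\end{abstract}

\section{Introduction}

In 1961, Lieb, Schultz and Mattis \cite{LSM} found an obstruction to a unique gapped ground state in the spin-$1/2$ antiferromagnetic chain. Their argument was generalized by Affleck and Lieb \cite{AL}, and taken to higher dimensions by Oshikawa \cite{Osh}, Hastings \cite{Has}, and Nachtergaele and Sims \cite{NS}. These works use a $U(1)$ symmetry and a translation. It was later argued that any projective on-site symmetry can replace the first, and that screws, glides and point group operations can replace the second \cite{WPVZ,PWJZ}.

Po, Watanabe, Jian and Zaletel \cite{PWJZ} proposed one criterion for all these cases. Move the spins in a way that respects the space group, fuse those that meet, and discard the integer spins. The \emph{lattice homotopy class} is called trivial if every spin can be removed in this way (definition \ref{def:LH}).

\begin{conjecture}[\cite{PWJZ}]\label{conj}
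A quantum magnet whose symmetry group is the product of a space group and an on-site group has a symmetric short-range entangled (SRE) state only if its lattice homotopy class is trivial.
\end{conjecture}

We make three remarks on this conjecture.
\begin{enumerate}
\item The converse is elementary once integer-spin ancillas are allowed, see section \ref{sec:LH}.
\item In one dimension, the obstructions from translations and reflections were proven by Ogata and Tasaki \cite{OT} and by Ogata, Tachikawa and Tasaki \cite{OTT}. See also \cite{KS}.
\item In higher dimensions there are physical arguments based on flux insertion \cite{PWJZ,YO}, on flat manifolds \cite{WPVZ}, and on a conjectural classification of phases by equivariant homology \cite{ET,LY}. See \cite{ZC} for a review. We know of no proof in the literature for $d=2$ or $d=3$.
\end{enumerate}
The main result of this paper is a proof of conjecture \ref{conj} for $d\le3$, for every space group, and for the on-site group $\ZZ_2\times\ZZ_2$. The result therefore also holds for $SO(3)$.

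Our starting point is the construction of Jappens \cite{Jap}. There, the on-site symmetry of a two-dimensional SRE state is truncated to a half-plane, corrected along the cut so that it preserves the state, and compared with its translate. This produces a class in $H^2(G,\TT)$, which measures the projective representation that crosses a cut \emph{per translation period}. We use the same idea for other lattice symmetries: a symmetry that acts freely on a cut should allow one to define the index per fundamental domain.

Let $Y$ be a bounded region. Truncating the symmetry to $Y$ gives an operator $\Theta$ on $\partial Y$. Its eigenvalue is $-1$ exactly when $Y$ contains an odd number of half-odd-integer spins. If an involution $s$ acts freely on $\partial Y$, then $\Theta$ descends to $\partial Y/s$, where it also has an eigenvalue $\pm1$. We prove that the first eigenvalue is the square of the second, so that it equals $1$. We then extend this to a rotation with two fixed points on $\partial Y$. A Sylow argument reduces every space group to these two situations or to a compact flat manifold.

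Section \ref{sec:setup} gives the setup and section \ref{sec:results} the results. In section \ref{sec:flat} we transfer an invertible state to flat manifolds. We define $\Theta$ in section \ref{sec:index} and study its truncations in section \ref{sec:repair}. Section \ref{sec:inv} treats involutions, and section \ref{sec:proof} contains the proofs of the theorems.

\section{Setup and definitions}\label{sec:setup}

\subsection{The quasi-local algebra and its symmetries}

Let $\Gamma$ be a space group, that is, a discrete cocompact group of isometries of $\RR^d$. Let $\Lambda\subset\RR^d$ be a discrete $\Gamma$-invariant set of sites. Each site carries a full matrix algebra $\cA_x$, and $\cA=\bigotimes_x\cA_x$ is the quasi-local $C^*$-algebra. The group $\Gamma$ acts by automorphisms, and $\gamma$ maps $\cA_x$ onto $\cA_{\gamma x}$.

A finite group $G$ acts by on-site automorphisms that commute with $\Gamma$. Some of them may be antilinear. At the site $x$ they are implemented by a projective representation, with a class $c_x\in H^2(G,\TT)$. As usual, antilinear elements act on $\TT$ by conjugation. The class $c_x$ is constant on $\Gamma$-orbits.

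When we write $G=\ZZ_2\times\ZZ_2$, the action is understood to be linear. Its generators are implemented by unitaries $X_x$ and $Z_x$, and we identify $c_x$ with the sign in
\begin{equation}
Z_xX_xZ_x^*=c_xX_x .
\end{equation}
The site is \emph{odd} if $c_x=-1$. For $\pi$-rotations of a spin $S$ about two orthogonal axes, $c_x=(-1)^{2S}$. For a bounded region $Y$ we put $c(Y)=\prod_{x\in Y}c_x$.

\subsection{Invertible states}

An automorphism $\alpha$ is \emph{quasi-local} if there is a function $f$, decaying faster than every power, such that
\begin{equation}
\|[\alpha(a),b]\|\le f(|x-y|)\,\|a\|\,\|b\|\qquad(a\in\cA_x,\ b\in\cA_y).
\end{equation}
By averaging over on-site unitaries, $\alpha(a)$ is then supported in a ball of radius $r$ about $x$, up to an error decaying faster than every power of $r$. Inverses and compositions are again quasi-local. Finite-depth circuits are examples. So are the locally generated automorphisms used in \cite{Oga,Jap}, by the Lieb--Robinson bounds of \cite{NSY}.

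\begin{definition}
A state $\omega$ on $\cA$ is \emph{invertible} if there is a state $\omega'$ of a second spin system on $\Lambda$, with bounded on-site dimension, such that
$\omega\otimes\omega'=\omega_0\circ\alpha$
for a pure product state $\omega_0$ and a quasi-local automorphism $\alpha$.
\end{definition}

No symmetry is required of $\omega'$, $\omega_0$ or $\alpha$. Every SRE state in the sense of \cite{Jap} is invertible.

\subsection{The lattice homotopy class}\label{sec:LH}

\begin{definition}\label{def:LH}
Let $G=\ZZ_2\times\ZZ_2$. The lattice homotopy class is \emph{trivial} if the set of odd sites is the boundary, modulo $2$, of a locally finite $\Gamma$-invariant sum of line segments. The endpoints of the segments may be any points of $\RR^d$.
\end{definition}

The segments are the trajectories of the odd spins in the description of \cite{PWJZ}.

Given such segments, put a singlet of two spins $1/2$ on each of them, and pair every original spin with an ancilla of the same spin. The total ancilla spin at each point is then an integer, and the product of singlets is a symmetric SRE state. This is the converse mentioned in the introduction.

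\section{Results}\label{sec:results}

\subsection{Statement of the results}

\begin{theorem}\label{thm:main}
Let $d\le3$, let $\Gamma$ be any space group and let $G=\ZZ_2\times\ZZ_2$. If there is an invertible state that is invariant under $G$ and $\Gamma$, then the lattice homotopy class is trivial.
\end{theorem}

\begin{theorem}\label{thm:free}
Let $d$ be arbitrary, let $\Gamma$ be torsion-free and let $G$ be any finite group, possibly with antilinear elements. If there is an invertible state that is invariant under $G$ and $\Gamma$, then
$\sum_{x\in\Lambda/\Gamma}c_x=0$ in $H^2(G,\TT)$.
\end{theorem}

Both theorems are proven in section \ref{sec:proof}.

For example, an odd site at an inversion centre makes the class non-trivial, because the segments ending there come in pairs. Theorem \ref{thm:main} thus excludes symmetric invertible states for spin $1/2$ on the pyrochlore lattice, although its unit cell contains four spins. It also excludes them for spin $1/2$ on $\ZZ^3$ when $\Gamma$ is generated only by $2\ZZ^3$ and the $\pi$-rotations about the coordinate axes.

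\subsection{Comparison with earlier work}

In one dimension, \cite{OTT} treats all unique gapped ground states. Our theorems concern invertible states, as conjecture \ref{conj} does, and we do not claim that a unique gapped ground state in higher dimensions is invertible. For space groups with torsion, we do not treat time reversal alone, on-site groups other than those containing $\ZZ_2\times\ZZ_2$ as above, or spin-orbit coupling.

Besides \cite{Jap}, we use the following ideas. Extracting indices from truncated symmetries goes back to Else and Nayak \cite{EN} and Ogata \cite{Oga}. The truncated swap of two copies of an invertible state is due to Kitaev, and is used for instance in \cite{Sop}. Putting a system on a flat manifold was proposed in \cite{WPVZ}, and lemma \ref{lem:vac} justifies this for invertible states. Lemma \ref{lem:cut} is a version of the split property argument \cite{Mat} behind the triviality of one-dimensional invertible states \cite{KSY}.

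\section{Invertible states on flat manifolds}\label{sec:flat}

From now on $\omega$ is invertible and invariant under $G$ and $\Gamma$.

\subsection{Rescaling}\label{sec:rescale}

We use the self-similarity of space groups \cite{ES}. Let $\mathcal L\subset\Gamma$ be the translation lattice, and let $m$ be an even multiple of $|\Gamma/\mathcal L|$. Take as origin the barycentre of the images of some point under coset representatives of $\Gamma/\mathcal L$. Then $\gamma(0)\in m^{-1}\mathcal L$ for all $\gamma\in\Gamma$. Hence, for $L\equiv1\pmod m$, the formula $\gamma^{(L)}(x)=L\gamma(x/L)$ identifies $\Gamma$ with a subgroup of itself of odd index $L^d$.

We move the site $x$ to $x/L$ and let $\gamma$ act through $\gamma^{(L)}$. This gives a sequence of systems with a fixed group $\Gamma$ and with lattice spacing tending to zero.

Below, operators, states and phases depend on $L$. Regions of space and numbers of factors do not. We write $a\approx b$ if $\|a-b\|\to0$ as $L\to\infty$. Estimates for all operators in a region are uniform over its unit ball.

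An operator is \emph{supported} in a compact set $K$ if, for every $\epsilon>0$, it is $\approx$ an operator acting within distance $\epsilon$ of $K$. A unitary has \emph{range} $\delta$ if conjugation by it or by its inverse enlarges supports by at most $\delta$. The same definition applies to automorphisms.

A bounded region contains $O(L^d)$ sites, while the tails of a quasi-local automorphism at a fixed distance are $O(L^{-\infty})$. Quasi-local automorphisms therefore have range $0$.

\subsection{Charts and layers}

Let a subgroup $\pi\subset\Gamma$ act freely on an open set $O\subset\RR^d$, and put $M=O/\pi$. Identifying the algebras along orbits gives a spin system on $M$ with an on-site action of $G$. We call it the \emph{physical layer}.

A \emph{chart} is an injective map of the form $x\mapsto\pi\gamma x$ from a convex open set $V\subset\RR^d$ into $M$. We use the same word for its image. The state $\omega$ defines a state in every chart, and these states agree on overlaps.

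We allow finitely many \emph{ancilla layers}. Such a layer is a copy of the infinite system in the state $\omega$ or $\omega'$, whose sites in $V$ are placed in $M$ by a chart. Operators act on it only in compact subsets of $V$. We take the sets $V$ much larger than the small regions in which the layers are used. We also allow single finite-dimensional ancillas in pure states. Layers are added when needed without a change of notation, and $G$ acts only on the physical layer.

The \emph{vacuum} of a chart is the tensor product of $\omega$ with the states of the ancillas. To \emph{disentangle} a chart is to add an inverse for each layer present and to apply the automorphisms $\alpha$. This turns the vacuum into a product state $|0\rangle$ on $\RR^d$. It changes neither supports nor ranges.

\subsection{The vacuum on $M$}

Let $U$ have compact closure in a chart. Add three layers in the states $\omega'$, $\omega$, $\omega'$. Together with the physical layer they form two copies of $\omega\otimes\omega'$. Let $F_U$ exchange the two copies at the sites of $U$, and put
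\begin{equation}
S_U=(\alpha\otimes\alpha)^{-1}(F_U).
\end{equation}
We replace $S_U$ by a unitary acting in the chart, with an error $O(L^{-\infty})$, and call it the \emph{reset} of $U$. It is supported in $\overline U$, has range $0$, and has vacuum expectation $\approx1$. The global exchange commutes with $\alpha\otimes\alpha$. So on operators supported in the interior of $U$, the reset acts as the exchange of the two copies.

\begin{lemma}\label{lem:reset}
Let $\cW=S_{U_1}\cdots S_{U_k}$, where each reset has its own ancillas. Let $K$ be compact and covered by the interiors of the $U_i$. Let $A$ act on the physical layer in $K$, and possibly on an external system. Then $\cW^*A\cW$ is $\approx$ an operator that acts trivially on the physical layer.
\end{lemma}

\begin{proof}
Choose $\epsilon>0$ such that every point within $\epsilon$ of $K$ is the centre of an $\epsilon$-ball contained in some $U_i$. Let $b$ be a physical operator at a site $y$ within $\epsilon$ of $K$, and conjugate it successively by the resets. All errors below are $O(L^{-\infty})$. The operator stays close to $y$ until we reach a reset with this $\epsilon$-ball in its region. That reset moves its physical part into an ancilla layer, and the remaining resets commute with the result. So $\cW b\cW^*$ commutes with $A$.

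The same conclusion holds for sites further from $K$, by the quasi-locality of the resets. Now average $\cW^*A\cW$ over the physical unitaries at each site where it acts.
\end{proof}

A state is \emph{vacuum on} an open set if every point of the set has a neighbourhood on which the state is $\approx$ the vacuum of a chart.

\begin{lemma}\label{lem:vac}
Let $N\subset M$ be open with compact closure. There is a state that is vacuum on $N$. Any two such states have $\approx$ equal restrictions to every compact $K\subset N$. If $\omega_M$ is one of them, and $A$ and $B$ have disjoint supports in $N$, then $\omega_M(AB)\approx\omega_M(A)\omega_M(B)$.
\end{lemma}

\begin{proof}
We give the proof for the physical layer. If there are other layers, reset each of them in the same way. Let $\omega_{\rm an}$ be the state of the ancillas of the resets.

Cover $\overline N$ by resets, take any state $\phi_0$, and put $\phi(A)=(\phi_0\otimes\omega_{\rm an})(\cW^*A\cW)$. Let $A$ be supported in a small ball in $N$. By lemma \ref{lem:reset}, $\phi(A)$ is independent of $\phi_0$ up to $o(1)$. We may thus take $\phi_0$ to be vacuum near the ball. Each reset preserves this property, since it has range $0$ and preserves the vacuum of its chart. So $\phi$ is vacuum on $N$.

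Next, let $\phi$ be vacuum on $N$. Cover $K$ by resets so small that $\phi$ is $\approx$ the vacuum near each $\overline{U_i}$. Each reset has expectation $\approx1$ in $\phi\otimes\omega_{\rm an}$, and so fixes its GNS vector up to $o(1)$. For $A$ supported in $K$ this gives
\begin{equation}\label{eq:vac}
\phi(A)\approx(\phi\otimes\omega_{\rm an})(\cW^*A\cW)\approx\omega_{\rm an}(\cW^*A\cW).
\end{equation}
The same resets can be used for two given states, which proves uniqueness. The last claim follows from \eqref{eq:vac}: $\cW$ has range $0$, and $\omega_{\rm an}$ is a product state up to a quasi-local automorphism.
\end{proof}

We always take $N$ large enough to contain all the supports that occur. By uniqueness, $\omega_M$ is $G$-invariant up to $o(1)$.

\begin{definition}
A unitary $C$ has \emph{eigenvalue} $\lambda\in\TT$ if $\omega_M(C)\approx\lambda$. It is \emph{inert} on an open set if the state $\omega_M(C^*\cdot C)$ is vacuum on that set.
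\end{definition}

Eigenvalues multiply, and a unitary with an eigenvalue is inert everywhere. If a product of two unitaries with disjoint supports has an eigenvalue, then so does each factor, by lemma \ref{lem:vac}. Finally, a unitary that is supported in a chart and is inert everywhere has an eigenvalue. Indeed, after disentangling it maps $|0\rangle$ to a state that is $\approx|0\rangle$ on a neighbourhood of its support.

\begin{lemma}\label{lem:compact}
If $M$ is compact, then $\sum_{x\in M}c_x=0$ in $H^2(G,\TT)$ for large $L$.
\end{lemma}

\begin{proof}
Let $\rho$ be the density matrix of $\omega_M$ on the physical layer. Let $\Phi$ be a purification, with marginal $\rho'$ on the external system. Cover $M$ by resets. Then $\cW$ has expectation $\approx1$ in both $|\Phi\rangle\langle\Phi|\otimes\omega_{\rm an}$ and $\rho\otimes\rho'\otimes\omega_{\rm an}$. These two states agree on the external system and the ancillas, so lemma \ref{lem:reset} gives $|\Phi\rangle\langle\Phi|\approx\rho\otimes\rho'$. Hence the largest eigenvalue of $\rho$ tends to $1$.

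The average of $\rho$ over $G$ is $\approx\rho$. For large $L$ it therefore has a simple largest eigenvalue. The eigenvector spans a one-dimensional projective representation of class $\sum_{x\in M}c_x$, so this class vanishes.
\end{proof}

\section{The index of a cut}\label{sec:index}

In sections \ref{sec:index}--\ref{sec:inv} we take $d=3$ and $G=\ZZ_2\times\ZZ_2$. Let $J$ be the automorphism that acts as conjugation by $Z_x$ at every physical site. Then $J^2=\mathrm{id}$.

\subsection{The operator $\Theta$}

Let $Y\subset M$ be a compact polyhedral region. Cover it by small convex open sets $B_i$, and let $\cW$ be the product of the resets of $U_i=Y\cap B_i$. For a bounded region $R$, define
\begin{equation}
X_R=\bigotimes_{x\in R}X_x,\qquad T_R=\cW^*X_R\cW,\qquad T'_R=c(R\setminus Y)\,J(T_R),\qquad \Theta_R=T_R^*T'_R .
\end{equation}
These unitaries are supported in $\overline R$ and have range $0$. The $T_R$ commute with each other and are multiplicative under disjoint unions, and the same holds for the $T'_R$. Moreover,
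\begin{equation}\label{eq:J}
J(\Theta_R)=\Theta_R^{-1}.
\end{equation}

\begin{lemma}\label{lem:gauss}
If $R$ contains a neighbourhood of $\partial Y$, then $\Theta_R$ has eigenvalue $c(Y)$.
\end{lemma}

\begin{proof}
Let $R'$ be disjoint from $R$. If $R'\subset Y$, then $T_{R'}$ acts only on ancillas by lemma \ref{lem:reset}. If $R'$ is outside $Y$, then $T_{R'}\approx X_{R'}$. In both cases $T'_{R'}\approx T_{R'}$, and so $\Theta_{R\cup R'}=T_R^*\Theta_{R'}T'_R\approx\Theta_R$.

We may thus assume that $R$ contains a neighbourhood of $Y$. Put $W=X_R^*T_R=(X_R^*\cW^*X_R)\cW$. Since the vacuum is $G$-invariant, both $W$ and $J(W)$ have eigenvalue $1$. Using $J(X_R)=c(R)X_R$, we get
\[
\Theta_R=c(R\setminus Y)\,c(R)\,W^*J(W)=c(Y)\,W^*J(W).\qedhere
\]
\end{proof}

\subsection{Circuits and their lifts}\label{sec:circuits}

Subdivide $\partial Y$ into small convex polygons, called \emph{faces}. Then fix $\delta>0$, sufficiently small in terms of this subdivision. Constants in $O(\delta)$ and $O(1)$ are independent of $\delta$.

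A \emph{circuit} is a word in unitaries, called \emph{gates}, each of which is supported in a chart. It is \emph{fine} if its gates have diameter $O(\delta)$ and it consists of $O(1)$ blocks of mutually commuting gates. A fine circuit has range $O(\delta)$.

We write $C\equiv C'$ if two circuits are related by finitely many of the following moves:
\begin{enumerate}
\item exchange adjacent gates with disjoint supports;
\item replace a subword supported in one chart by another word in that chart whose product is $\approx$ the same.
\end{enumerate}
If $C'$ is obtained by omitting some gates of a fine circuit $C$, then
\begin{equation}\label{eq:peel}
C\equiv C''C',
\end{equation}
where $C''$ is fine and is supported within $O(\delta)$ of the omitted gates. To see this, move the omitted gates to the left, conjugating each by the retained gates that it meets. The same can be done on the other side.

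Let $R$ be the $\delta$-neighbourhood of $\partial Y$, and put $\Theta=\Theta_R$. For a face $F$, let $F^-$ be the polygon obtained by moving its sides inwards by a large fixed multiple of $\delta$. Let $R_F$ be the prism in $R$ over $F^-$. Partition $R$ into cells of diameter $O(\delta)$, in such a way that each $R_F$ is a union of cells. The operators $T^*$ and $T'$ of these cells write $\Theta$ as a fine circuit with two blocks, and $\Theta_{R_F}$ is a subcircuit.

We call $F$ \emph{plain} if some neighbourhood of $\overline{R_F}$ meets only one of the $B_i$ and is contained in it. Any set of faces can be made plain: use a slightly larger prism for each of them, and cover the rest of $Y$ by small balls.

Finally, let $s\in\Gamma$ induce an involution of $M$. Remove its fixed points, and let $\bar M$ be the quotient. It is again a manifold of the kind considered in section \ref{sec:flat}. Every chart of $\bar M$ has two lifts, which are exchanged by $s$. The \emph{lift} of a circuit on $\bar M$ is obtained by doubling each ancilla layer and replacing each gate by its two copies. Lifting respects $\equiv$, since both moves are local. A fine circuit is inert near a point if and only if its lift is inert near the preimages.

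A circuit is \emph{good} if each of its gates has an eigenvalue. If a good circuit has eigenvalue $\mu$, then its lift has eigenvalue $\mu^2$. Our aim is to show that $\Theta$ is equivalent to the lift of a good circuit.

\section{Correcting truncated circuits}\label{sec:repair}

The first two lemmas concern a disentangled chart, with product vacuum $|0\rangle$.

\begin{lemma}\label{lem:pure}
Let $\xi=C|0\rangle$, where $C$ is a compactly supported unitary with range less than $\epsilon$. Let $K$ be a bounded region. Suppose that, for each $x\in\partial K$, the restriction of $\xi$ to the ball $B(x,4\epsilon)$ is $\approx$ a product between $K$ and its complement. Then there is a unitary $u$ acting in $K$ such that $u\xi$ is $\approx|0\rangle$ on $K$.
\end{lemma}

\begin{proof}
Let $F_K$ exchange two copies of the system in $K$. The vectors $F_K(\xi\otimes\xi)$ and $\xi\otimes\xi$ have $\approx$ equal restrictions to every ball of radius $2\epsilon$. For balls that meet $\partial K$ this follows from the hypothesis, and for the other balls it is clear.

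Consequently, $(C\otimes C)^*F_K(\xi\otimes\xi)$ is $\approx$ the product vacuum on every ball of radius $\epsilon$. Finitely many such balls cover the supports involved. By a union bound, this vector is therefore $\approx$ the vacuum up to a phase. So the marginal $\rho_K$ of $\xi$ satisfies
\[
\operatorname{Tr}\rho_K^2=\langle\xi\otimes\xi,F_K(\xi\otimes\xi)\rangle\to1 .
\]
Let $u$ map the leading eigenvector of $\rho_K$ to $|0\rangle$.
\end{proof}

In the next lemma, distances are measured in the original lattice units. Let $q_x$ be the projection onto the orthogonal complement of $|0\rangle$ at $x$.

\begin{lemma}\label{lem:cut}
Let $\xi=\omega_0\circ\beta$, where $\beta$ is quasi-local with decay function $f$. Suppose that $\xi(q_x)\le f(\dist(x,\ell))$ for a line $\ell$. Let $\Pi$ be the plane orthogonal to $\ell$ at a point $p$. For large $r$, there is a unitary acting on $B(p,r)$ and on two ancillas in this ball, one on each side of $\Pi$, that maps $\xi$ to within $\varepsilon(r)$ of a product state across $\Pi$. Here $\varepsilon(r)\to0$, uniformly over all such data with the given $f$.
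\end{lemma}

\begin{proof}
Write $\cA=\cA_+\otimes\cA_-$ for the two sides of $\Pi$. In this proof, ``close'' means up to an error that tends to zero uniformly as $r\to\infty$. Divide the sites outside $B(p,r)$ into the set $C_r$ where $\dist(x,\Pi)>\dist(x,\ell)$, and the remaining set $N_r$.

On $N_r$ we have $\dist(x,\ell)\ge|x-p|/\sqrt2$. So $\sum_{x\in N_r}\xi(q_x)$ is close to $0$. Outside the ball, $\xi$ is thus close to $\omega_0|_{N_r}\otimes\xi|_{C_r}$.

Let $\theta_1$ be the automorphism that exchanges two copies of $\cA_+$, and put
\[
\theta_2=(\beta\otimes\beta)^{-1}\circ\theta_1\circ(\beta\otimes\beta).
\]
Then $\theta_2$ preserves $\xi\otimes\xi$. On the doubled algebra at $x$, the norm $\epsilon_x$ of $\theta_1-\theta_2$ decays faster than every power of $\dist(x,\Pi)$. Hence $\sum_{x\in C_r}\epsilon_x$ is close to $0$.

Fix a finite subset of $C_r$, and let $w$ be the Haar average of $\theta_1(u)\theta_2(u)^*$ over the product unitaries $u$ on this subset. Then $\|w-1\|\le\sum\epsilon_x$, and $\theta_1(A)w=w\theta_2(A)$ for all $A$ on the subset. It follows that $\theta_1$ and $\theta_2$ are close in norm on the doubled algebra of $C_r$. So the restriction of $\xi\otimes\xi$ to $C_r$ is close to being $\theta_1$-invariant. Restricting to one copy shows that $\xi|_{C_r}$ is close to a product across $\Pi$.

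We have shown that $\xi$ is close to $\xi|_{\cA_+}\otimes\xi|_{\cA_-}$ outside $B(p,r)$. Both are factor states, because $\xi$ is pure. Two factor states whose difference tends to zero in norm outside growing finite regions are quasi-equivalent \cite[Corollary 2.6.11]{BR}. So $\cA_+$ and $\cA_-$ generate type I factors in the GNS representation of $\xi$. The GNS space therefore splits as $\cH_{B(p,r)}\otimes\cH_+\otimes\cH_-$.

The marginal on $\cH_+\otimes\cH_-$ is close in trace norm to a product $\rho_+\otimes\rho_-$. Approximate $\rho_\pm$ by density matrices of finite rank, and purify each by its own ancilla. By Uhlmann's theorem \cite{Uhl}, two purifications of close states are close up to a unitary on the purifying system. This gives a unitary on the ball and the ancillas that maps $\xi$ close to the product of $|0\rangle_{B(p,r)}$ and the two purifications.
\end{proof}

We return to rescaled units.

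\begin{lemma}\label{lem:face}
For a plain face $F$, there is a fine circuit $u_F$, supported within $O(\delta)$ of $\partial F$, such that $u_F\Theta_{R_F}$ has eigenvalue $1$.
\end{lemma}

\begin{proof}
Only one reset acts near $R_F$, and its region coincides there with a half-space $H$. We work in its chart and disentangle its four layers. Put $\xi=\Theta_{R_F}|0\rangle$. Two observations apply.
\begin{enumerate}
\item Away from $\partial H$, the operators $T_{R_F}$ and $T'_{R_F}$ induce the same automorphism. Inside $H$ it is conjugation by $X_{R_F}$ on an ancilla layer. Outside $H$ it is conjugation by $X_{R_F}$ on the physical layer.
\item Away from $\partial R_F$, the operator $\Theta_{R_F}$ acts either trivially or as if $X$ were not truncated. In the second case it acts as a composition of automorphisms that preserve the vacuum.
\end{enumerate}
So $\xi$ is vacuum away from the polygonal curve $\partial F^-$.

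Choose points $p_j$ on the sides of $\partial F^-$, with spacing $O(\delta)$ and at distance at least $\delta$ from each other and from the other sides. Near $p_j$, the prism $R_F$ coincides with a half-space $R_j$ whose boundary is orthogonal to $\partial H$. Replace the reset region by $H$ and $R_F$ by $R_j$. The formula for $\Theta$ then defines a composition of a fixed number of automorphisms $(\alpha\otimes\alpha)^{\pm1}$ and on-site automorphisms. It is therefore quasi-local, uniformly in $L$ and $j$.

The resulting state $\xi_j$ is $\approx\xi$ on $B(p_j,\delta/2)$. Let $\ell_j=\partial H\cap\partial R_j$. Every site $x$ is at distance at least $\dist(x,\ell_j)/\sqrt2$ from one of the two planes. By the two observations, $\xi_j$ thus satisfies the hypothesis of lemma \ref{lem:cut}.

Apply that lemma with $r=L^{1/2}$ lattice units. We obtain unitaries $v_j$, supported in $\{p_j\}$, such that $\xi'=\prod_jv_j\,\xi$ is $\approx$ a product across the plane $\Pi_j$ on $B(p_j,\delta/2)$. The unitary $\prod_jv_j\,\Theta_{R_F}$ has range $0$.

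The planes $\Pi_j$ cut a thin tube around $\partial F^-$ into pieces $K_j$ of diameter $O(\delta)$. Near each point of $\partial K_j$, the state $\xi'$ is vacuum or a product across one of these planes. Lemma \ref{lem:pure}, with $\epsilon$ small, gives unitaries $u_j$ acting in $K_j$ such that $\prod_ju_j\,\xi'$ is $\approx|0\rangle$ up to a phase. Take $u_F=\prod_ju_j\prod_jv_j$, adjust its phase, and undo the disentangling.
\end{proof}

\begin{lemma}\label{lem:graph}
Let $\cG\subset\bar M$ be a fixed finite graph with short straight edges, and let $\cG_0$ be a subgraph. Let $C$ be a fine circuit supported within $O(\delta)$ of $\cG$ and inert outside an $O(\delta)$-neighbourhood of $\cG_0$. Then, for small $\delta$,
\[
C\equiv wP,
\]
where $P$ is good and $w$ is fine and supported within $O(\delta)$ of $\cG_0$. In particular, if $\cG_0=\emptyset$, then $C$ has an eigenvalue $\mu$ and its lift has eigenvalue $\mu^2$.
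\end{lemma}

\begin{proof}
For each edge $e$ not in $\cG_0$, remove from both ends a piece whose length is a large multiple of $\delta$. Let $C_e$ consist of the gates of $C$ that lie along the remaining segment. The circuits $C_e$ have disjoint supports.

Away from the two ends of its segment, $C_e$ acts either as $C$ or trivially. So it is inert outside two balls of radius $O(\delta)$. Disentangle a chart containing $e$, and apply lemma \ref{lem:pure} to two larger concentric balls, still of radius $O(\delta)$. Their boundaries lie well inside the region where the state is vacuum. This gives a product $u_e$ of two gates such that $g_e=u_eC_e$ has an eigenvalue. We regard $g_e$ as a single gate.

By \eqref{eq:peel}, $C\equiv C_1\prod_eg_e$, where $C_1$ is fine and supported within $O(\delta)$ of $\cG_0$ and the vertices. For each vertex $v\notin\cG_0$, combine the gates of $C_1$ near $v$ into one gate $h_v$. It is inert, because $C$ is inert there and the $g_e$ have eigenvalues. As $h_v$ is supported in a chart, it has an eigenvalue. Put $P=\prod_vh_v\prod_eg_e$, and let $w$ be the rest of $C_1$.
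\end{proof}

\section{Regions that are invariant under an involution}\label{sec:inv}

A bar denotes an object on $\bar M$, and the same symbol without a bar denotes its lift.

\subsection{Free action on the boundary}

\begin{lemma}\label{lem:free}
Let $s\in\Gamma$ induce an involution of $M$ that preserves $Y$ and has no fixed points on $\partial Y$. Then $c(Y)=1$ for large $L$.
\end{lemma}

\begin{proof}
Choose the faces, the cells and the resets near $\partial Y/s$ on $\bar M$, with all faces plain, and lift them. Complete the cover of $Y$ by balls that stay away from $R$. Then $\Theta$ is the lift of a fine circuit $\bar\Theta$. By lemma \ref{lem:gauss}, $\Theta$ has eigenvalue $c(Y)$, so $\bar\Theta$ is inert.

Apply \eqref{eq:peel} to the subcircuits $\bar\Theta_{R_F}$ and use lemma \ref{lem:face}. This gives
\[
\bar\Theta\equiv\bar C\prod_F\bar g_F,\qquad \bar g_F=\bar u_F\bar\Theta_{R_F}.
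\]
Each $\bar g_F$ is supported in a chart and has eigenvalue $1$. The circuit $\bar C$ is fine, inert, and supported within $O(\delta)$ of the edges of the subdivision.

By lemma \ref{lem:graph}, $\bar\Theta$ is equivalent to a good circuit. If $\mu$ is its eigenvalue, then $c(Y)\approx\mu^2$. The vacuum on $\bar M$ is $J$-invariant, so \eqref{eq:J} gives $\mu\approx\mu^{-1}$. Hence $c(Y)\approx1$. Since $c(Y)=\pm1$, the claim follows.
\end{proof}

\subsection{Two fixed points}

\begin{lemma}\label{lem:axis}
Let $M=\RR^3$ and let $s\in\Gamma$ be a rotation by $\pi$. Let $t\in\Gamma$ have finite order, commute with $s$, and reverse its axis. Let $Y$ be a right prism around this axis that is invariant under $s$ and $t$. Then $c(Y)=1$ for large $L$.
\end{lemma}

\begin{proof}
Subdivide $\partial Y$ in an $s$-invariant way, such that the axis passes through the interiors of two faces $F_1$ and $F_2=tF_1$. Put $D_i=R_{F_i}$. Let $\cG_0$ be the image of $\partial F_1\cup\partial F_2$ in $\bar M$.

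Choose the resets near $R$ as lifts from $\bar M$, except for those in a thin cylinder around the axis. Make all faces other than $F_1,F_2$ plain. Choose the resets and cells near $D_2$ as the $t$-images of those near $D_1$, in the same order. This is consistent because $t$ commutes with $s$.

Let $Q$ be obtained from $R$ by removing a slightly thicker cylinder, and put $A_i=D_i\cap Q$. The circuits $\Theta_Q$ and $\Theta_{A_i}$ are lifts.

Use \eqref{eq:peel} to move the subcircuits of $D_1$ and $D_2$ to the left, and those of the plain faces to the right. Apply lemma \ref{lem:face} to the plain faces. What remains in the middle is a fine circuit near the edges, and it is inert away from $\cG_0$. Apply lemma \ref{lem:graph} to it. None of these steps modifies the gates near the axis, so we obtain both
\begin{equation}\label{eq:two}
\bar\Theta_Q\equiv\bar\Theta_{A_1}\bar\Theta_{A_2}\,\bar w_1\bar w_2\,\bar P
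\qquad\text{and}\qquad
\Theta\equiv\Theta_{D_1}\Theta_{D_2}\,w_1w_2\,P .
\end{equation}
Here $\bar w_i$ is fine and supported near the image of $\partial F_i$. The circuit $\bar P$ is good and stays away from the cylinder.

Put $h_i=\Theta_{D_i}w_i$. Since $\Theta$ and $P$ have eigenvalues, so does $h_1h_2$. The two factors have disjoint supports, so each $h_i$ has an eigenvalue.

We may assume that $\bar w_2$ is the $t$-image $\bar w_2'$ of $\bar w_1$. Indeed, $\Theta_{D_2}w_2'$ is the $t$-image of $h_1$ and has an eigenvalue. So $(w_2')^{-1}w_2$ has an eigenvalue, and $(\bar w_2')^{-1}\bar w_2$ is inert. By lemma \ref{lem:graph} it is equivalent to a good circuit, which we absorb into $\bar P$.

Now $h_1$ and $h_2$ have the same eigenvalue $\lambda$. Let $\mu$ be the eigenvalue of $\bar P$. Lemma \ref{lem:gauss} and \eqref{eq:two} give
\begin{equation}\label{eq:cY}
c(Y)\approx\lambda^2\mu^2 .
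\end{equation}

Put $\bar U_i=\bar\Theta_{A_i}\bar w_i$. By \eqref{eq:J},
\[
\bar E_i:=J(\bar U_i)\bar U_i=\bigl(\bar\Theta_{A_i}^{-1}J(\bar w_i)\bar\Theta_{A_i}\bigr)\bar w_i .
\]
Conjugating $J(\bar w_i)$ gate by gate, we regard $\bar E_i$ as a fine circuit near $\cG_0$. From $\bar U_1\bar U_2\approx\bar\Theta_Q\bar P^{-1}$ and \eqref{eq:J}, we get
\[
\bar E_1\bar E_2\approx\bigl(\bar\Theta_Q^{-1}J(\bar P)^{-1}\bar\Theta_Q\bigr)\,\bar P^{-1}.
\]
The circuit $\bar\Theta_Q$ is inert on a neighbourhood of the support of $\bar P$. By lemma \ref{lem:vac}, the bracket therefore has eigenvalue $\mu^{-1}$. So $\bar E_1\bar E_2$ has eigenvalue $\mu^{-2}$. Its two factors have disjoint supports and are related by $t$. They thus have a common eigenvalue $\nu$, with $\nu^2\approx\mu^{-2}$.

By lemma \ref{lem:graph}, the lift $E_1$ has eigenvalue $\nu^2$. On the other hand, $w_1$ is supported away from the axis, and so
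\[
E_1\approx\Theta_{D_1}^{-1}J(w_1)\Theta_{D_1}w_1=J(h_1)h_1 .
\]
This operator has eigenvalue $\lambda^2$. Hence $\lambda^2\approx\nu^2\approx\mu^{-2}$, and \eqref{eq:cY} gives $c(Y)=1$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\begin{proof}[Proof of theorem \ref{thm:free}]
The manifold $M=\RR^d/\Gamma$ is compact. In section \ref{sec:rescale}, take $m$ divisible by $|G|$, which annihilates $H^2(G,\TT)$. After rescaling, each original orbit gives $L^d$ sites of $M$. Lemma \ref{lem:compact} gives $L^d\sum_{x\in\Lambda/\Gamma}c_x=0$, and $L\equiv1\pmod{|G|}$.
\end{proof}

For theorem \ref{thm:main} we need a description of the non-trivial classes. It is related to the description by irreducible Wyckoff positions in \cite{LY}. A finite $2$-subgroup of $\Gamma$ is \emph{maximal} if it is not properly contained in another finite $2$-subgroup.

\begin{lemma}\label{lem:sylow}
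Suppose that the lattice homotopy class is non-trivial. Then there is a maximal finite $2$-subgroup $P$, with fixed subspace $E$, and a subgroup $N'\supset P$ of its normalizer, such that:
\begin{enumerate}
\item $N'/P$ acts freely and cocompactly on $E$;
\item $E/N'$ contains an odd number of odd sites.
\end{enumerate}
The group $N'$ depends only on $\Gamma$ and $P$.
\end{lemma}

\begin{proof}
Write $\Gamma_x$ for the stabilizer of $x$. If a subgroup $P$ fixes $x$ and $y$, then the invariant chain $\sum_{\gamma\in\Gamma/P}\gamma[x,y]$ has boundary
\begin{equation}\label{eq:chain}
[\Gamma_x:P]\,\Gamma x+[\Gamma_y:P]\,\Gamma y\pmod2 .
\end{equation}
Let $x$ be an odd site and let $P$ be a Sylow $2$-subgroup of $\Gamma_x$.

If $P$ is not maximal, take for $y$ a fixed point of a larger finite $2$-subgroup. Then \eqref{eq:chain} shows that the orbit $\Gamma x$ is a boundary.

If $P$ is maximal, it is a Sylow subgroup of $\Gamma_y$ for every $y\in E$. Then \eqref{eq:chain} shows that the sum of any two orbits meeting $E$ is a boundary. Let $N$ be the normalizer of $P$. By the conjugacy of Sylow subgroups, an orbit that meets $E$ does so in a single $N$-orbit. Since the class is non-trivial, there is thus a maximal $P$ for which $E/N$ contains an odd number of odd sites.

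The group $N$ acts cocompactly on $E$, because the lattice translations that commute with $P$ span the direction of $E$. Let $N'$ be the preimage in $N$ of a Sylow $2$-subgroup of its point group that contains the image of $P$. Then $[N:N']$ is odd.

The stabilizer in $N'$ of a point of $E$ is a finite $2$-group containing $P$, so it equals $P$. This proves the first claim. The $N$-orbit of $y\in E$ splits into $[N:N']/[N_y:P]$ orbits of $N'$. This number is odd, which proves the second claim.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
First let $d=3$, and suppose that the class is non-trivial. It remains non-trivial for each rescaled system. Indeed, suppose that a bounding chain is invariant under a subgroup of odd index. Summing its images over the cosets gives a $\Gamma$-invariant chain with the same boundary.

The group $\Gamma$ has finitely many conjugacy classes of finite subgroups. Along a subsequence of $L$, lemma \ref{lem:sylow} therefore holds with the same $P$, $E$ and $N'$. We distinguish four cases.

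\emph{Case $\dim E=3$.} Here $P$ is trivial, and $\RR^3/N'$ is a compact manifold with an odd number of odd sites. This contradicts lemma \ref{lem:compact}.

\emph{Case $\dim E=2$.} Here $P$ is generated by a reflection $s$. Let $\pi\subset N'$ be the subgroup that preserves each side of $E$. Then $N'=\pi\times P$, and $\pi$ acts freely on $\RR^3$. Let $Y$ be the image in $M=\RR^3/\pi$ of a slab centred on $E$. The sites of $Y$ outside $E/\pi$ are paired by $s$, so $c(Y)=-1$. Since $s$ exchanges the two components of $\partial Y$, this contradicts lemma \ref{lem:free}.

\emph{Case $\dim E=1$.} Here $P$ acts on the plane normal to $E$ as a $2$-group with no non-zero fixed vector. It thus contains a non-trivial rotation, and hence the rotation $s$ by $\pi$. The group $N'/P$ is infinite cyclic. Let $t\in N'$ represent a generator. Then $t$ commutes with $s$, and $\langle t\rangle$ acts freely on $\RR^3$.

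On $M=\RR^3/\langle t\rangle$, the fixed set of $s$ is $E/\langle t\rangle=E/N'$. Let $Y$ be the image of an infinite prism around $E$ that is invariant under $s$ and $t$. Again $c(Y)=-1$, which contradicts lemma \ref{lem:free}.

\emph{Case $\dim E=0$.} Here $E$ is an odd site, and we take $M=\RR^3$. Suppose first that $P$ contains no non-trivial rotation. Then $P$ has order $2$ and is generated by the inversion at $E$. A cube $Y$ centred at $E$ has $c(Y)=-1$, which contradicts lemma \ref{lem:free}.

Otherwise, the rotations in $P$ form a non-trivial normal subgroup of a $2$-group. This subgroup contains a central element $s$ of order $2$, which is a rotation by $\pi$. The group $P$ preserves the axis of $s$ but fixes only the point $E$. So some $t\in P$ reverses the axis. Let $Y$ be a prism as in lemma \ref{lem:axis}. Its sites off the axis are paired by $s$, and its sites on the axis, other than $E$, are paired by $t$. So $c(Y)=-1$, which contradicts lemma \ref{lem:axis}.

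This proves the theorem for $d=3$.

For $d<3$, take the infinite tensor product of copies of $\omega$ indexed by $\ZZ^{3-d}$, as in \cite{Jap}. It is an invertible state on $\Lambda\times\ZZ^{3-d}$ that is invariant under $G$ and $\Gamma\times\ZZ^{3-d}$. So there is an invariant chain in $\RR^3$ bounding its odd sites. Take one segment from each $\ZZ^{3-d}$-orbit of this chain and project to $\RR^d$. The result is a locally finite $\Gamma$-invariant chain whose boundary is the set of odd sites of $\Lambda$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AL} I. Affleck and E. H. Lieb, A proof of part of Haldane's conjecture on spin chains, Lett. Math. Phys. 12 (1986) 57.
\bibitem{BR} O. Bratteli and D. W. Robinson, \emph{Operator Algebras and Quantum Statistical Mechanics 1}, Springer.
\bibitem{EN} D. V. Else and C. Nayak, Classifying symmetry-protected topological phases through the anomalous action of the symmetry on the edge, Phys. Rev. B 90 (2014) 235137.
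\bibitem{ET} D. V. Else and R. Thorngren, Topological theory of Lieb-Schultz-Mattis theorems in quantum spin systems, Phys. Rev. B 101 (2020) 224437.
\bibitem{ES} D. Epstein and M. Shub, Expanding endomorphisms of flat manifolds, Topology 7 (1968) 139.
\bibitem{Has} M. B. Hastings, Lieb-Schultz-Mattis in higher dimensions, Phys. Rev. B 69 (2004) 104431.
\bibitem{Jap} T. Jappens, SPT indices emerging from translation invariance in two-dimensional quantum spin systems, arXiv:2202.11758.
\bibitem{KS} A. Kapustin and N. Sopenko, Anomalous symmetries of quantum spin chains and a generalization of the Lieb-Schultz-Mattis theorem, arXiv:2401.02533.
\bibitem{KSY} A. Kapustin, N. Sopenko and B. Yang, A classification of invertible phases of bosonic quantum lattice systems in one dimension, J. Math. Phys. 62 (2021) 081901.
\bibitem{LSM} E. Lieb, T. Schultz and D. Mattis, Two soluble models of an antiferromagnetic chain, Ann. Phys. 16 (1961) 407.
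\bibitem{LY} C. Liu and W. Ye, Crystallography, group cohomology, and Lieb-Schultz-Mattis constraints, arXiv:2410.03607.
\bibitem{Mat} T. Matsui, The split property and the symmetry breaking of the quantum spin chain, Commun. Math. Phys. 218 (2001) 393.
\bibitem{NS} B. Nachtergaele and R. Sims, A multi-dimensional Lieb-Schultz-Mattis theorem, Commun. Math. Phys. 276 (2007) 437.
\bibitem{NSY} B. Nachtergaele, R. Sims and A. Young, Quasi-locality bounds for quantum lattice systems I, J. Math. Phys. 60 (2019) 061101.
\bibitem{Oga} Y. Ogata, An $H^3(G,\TT)$-valued index of symmetry-protected topological phases with on-site finite group symmetry for two-dimensional quantum spin systems, Forum Math. Pi 9 (2021) e13.
\bibitem{OTT} Y. Ogata, Y. Tachikawa and H. Tasaki, General Lieb-Schultz-Mattis type theorems for quantum spin chains, Commun. Math. Phys. 385 (2021) 79.
\bibitem{OT} Y. Ogata and H. Tasaki, Lieb-Schultz-Mattis type theorems for quantum spin chains without continuous symmetry, Commun. Math. Phys. 372 (2019) 951.
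\bibitem{Osh} M. Oshikawa, Commensurability, excitation gap, and topology in quantum many-particle systems on a periodic lattice, Phys. Rev. Lett. 84 (2000) 1535.
\bibitem{PWJZ} H. C. Po, H. Watanabe, C.-M. Jian and M. P. Zaletel, Lattice homotopy constraints on phases of quantum magnets, Phys. Rev. Lett. 119 (2017) 127202.
\bibitem{Sop} N. Sopenko, An index for invertible phases of 2d many-body quantum systems, arXiv:2410.02059.
\bibitem{Uhl} A. Uhlmann, The ``transition probability'' in the state space of a $*$-algebra, Rep. Math. Phys. 9 (1976) 273.
\bibitem{WPVZ} H. Watanabe, H. C. Po, A. Vishwanath and M. P. Zaletel, Filling constraints for spin-orbit coupled insulators in symmorphic and nonsymmorphic crystals, Proc. Natl. Acad. Sci. USA 112 (2015) 14551.
\bibitem{YO} Y. Yao and M. Oshikawa, Twisted boundary condition and Lieb-Schultz-Mattis ingappability for discrete symmetries, arXiv:2010.09244.
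\bibitem{ZC} L. Zou and M. Cheng, Lieb-Schultz-Mattis anomalies and anomaly matching, arXiv:2604.00347.
\end{thebibliography}

\end{document}
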